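\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ProbA}{Problem A}
\newtheorem*{ProbB}{Problem B}
\newtheorem{prob}{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}

\begin{document}

\title[Superintegrable metrics and the gap conjecture]{Two-dimensional superintegrable metrics with one linear integral and one integral of arbitrary degree, and Kruglikov's gap conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all Riemannian surface metrics that have a Killing vector field and a further polynomial integral of any degree, both locally and on the sphere, and we determine their algebras of integrals.

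With no symmetry assumption, we prove that a metric of non-constant curvature has at most $(\lfloor d/2\rfloor+1)^2$ linearly independent integrals of degree $d$. This is sharp for every $d$. For $d=3$ it is Kruglikov's conjecture, and equality forces the metric to be one of those described by Matveev and Shevchishin.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and statement of the problems}
Let $M$ be a connected surface with a $C^\infty$ Riemannian metric $g$, and put $H=g^{ij}p_ip_j$. An \emph{integral of degree $d$} is a function $F$ on $T^*M$ that satisfies $\{H,F\}=0$ and is a homogeneous polynomial of degree $d$ in the momenta. We allow complex coefficients. The space $\F_d=\F_d(M)$ of these integrals is the complexification of the space of real ones, and $\F=\bigoplus_d\F_d$ is a graded algebra. Real linear integrals correspond to Killing vector fields. A metric of non-constant curvature with $\dim\F_2\ge4$ is called \emph{Darboux-superintegrable}.

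Matveev and Shevchishin \cite[Theorem 1.1]{MS} described the metrics that have a linear integral $L$ and a cubic integral functionally independent of $H$ and $L$. They also showed that $\dim\F_3=4$ for these metrics, unless the curvature is constant. We remove the restriction on the degree from their classification. From their dimension count we remove both this restriction and the hypothesis that $L$ exists. That is, we solve the following two problems.

\begin{ProbA}[cf.\ {\cite[Problem 1]{MS}}]
\emph{Find, locally and on the sphere, all metrics with a linear integral $L$ and an integral of arbitrary degree functionally independent of $H$ and $L$.}
\end{ProbA}

\begin{ProbB}[cf.\ {\cite[\S12]{Kr}}]
\emph{Find the largest value of $\dim\F_d$ for metrics of non-constant curvature, and the metrics that attain it.}
\end{ProbB}

Problem A was treated in degree two by Koenigs \cite{Koe}, in degree three in \cite{MS}, and in degree four by Novichkov \cite{No}. Valent, Duval and Shevchishin \cite{VDS} integrated the equations of \cite{MS} and found the cubic solutions on the sphere. Dullin, Matveev, Palshin and Scapucci \cite{DMPS} recently obtained these solutions by an algebraic method, and suggested that it might extend to higher degrees. In arbitrary degree, Valent constructed families of examples \cite{V1,V2,V3}. To our knowledge no complete list was known above degree four.

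The answer to Problem B is $4$ for $d=2$, by \cite{Koe}. For $d=3$, Kruglikov \cite[Theorem 8]{Kr} proved the bound $7$ and conjectured that the answer is $4$. His conjecture was confirmed in \cite{MS} for metrics with a Killing field.

\subsection{Main result: local normal forms in all degrees}
Near a point where a Killing field does not vanish, there are coordinates on a rectangle $I\times I'$ in which
\begin{equation}\label{metric}
g=r(x)^2(dx^2+dy^2),\qquad r>0,\qquad L=p_y .
\end{equation}
If $r$ is constant, the metric is flat. We exclude this case.

\begin{thm}\label{local}
Let $r$ be non-constant. The metric \eqref{metric} has an integral functionally independent of $H$ and $L$ if and only if $r$ satisfies one of the following \emph{principal equations}, in which all constants are complex.

\smallskip\noindent{\rm(i)} At all points where no $w_j$ vanishes,
\begin{equation}\label{eqi}
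\frac{r_x}{r}\sum_{j=1}^n\frac1{w_j}=\nu .
\end{equation}
Here $\nu\ne0$ is a constant, and the $w_j(x)$ are complex-valued real-analytic functions with $w_j^2=1-b_jr^2$ for constants $b_j$. No two of the $w_j$ are opposite. They may repeat, and their multiplicities have greatest common divisor $1$.

\smallskip\noindent{\rm(ii)} For some $l\ge0$,
\begin{equation}\label{eqii}
x=P_0(r^2)+\sum_{j=1}^l\frac{P_j(r^2)}{(r^2-a_j)^{m_j-1/2}} .
\end{equation}
Here the constants $a_j$ are distinct and are not values of $r^2$, the $m_j$ are positive integers, and the $P_j$ are polynomials with $\deg P_j<m_j$ and $P_j(a_j)\neq0$ for $j\ge1$. In this case let $m_0=\deg P_0$, with $m_0=0$ if $P_0=0$. Let $\varepsilon=1$ if some $a_j$ is zero and $\varepsilon=0$ otherwise, and put
\[
N=H^{m_0}L^{-\varepsilon}\prod_{j=1}^l(L^2-a_jH)^{m_j},\qquad n=2(m_0+\dots+m_l)-\varepsilon .
\]

The two cases exclude each other. In both, $r$ is real-analytic, and $\F$ is generated by $H$, $L$ and two integrals of degree $n$, subject to a single relation. In case {\rm(i)} these are
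\[
F_\pm=e^{\pm i\nu y}r^{-n}\prod_{j=1}^n(p_x\pm iw_jp_y),\qquad F_+F_-=\prod_{j=1}^n(H-b_jL^2).
\]
In case {\rm(ii)} they are
\[
F_1=yN+p_xG,\qquad F_2=y^2N+2yp_xG-2L\int_{x_0}^xG\,dx,
\]
with $F_1^2-NF_2\in\C[H,L]$. Here $G$ is the polynomial in $H,L$ with coefficients depending on $x$ that is constructed in \S\ref{case2}, the integration acts on these coefficients, and $x_0\in I$ is arbitrary. In both cases
\begin{equation}\label{hilb}
\sum_{d\ge0}\dim\F_d\;t^d=\frac{1+t^n}{(1-t)(1-t^2)(1-t^n)} .
\end{equation}
\end{thm}

Thus $n$ is the least degree of an additional integral. The values $n=1,2,3$ give the metrics of constant curvature, the metrics of Koenigs, and the new metrics of \cite{MS}, respectively.

\begin{rem}[Explicit form and reality]
No differential equation remains to be solved. Where $r_x\neq0$, case (i) says that
\[
g=\Bigl(\frac1\nu\sum_{j=1}^n\frac{\pm1}{\sqrt{1-b_jr^2}}\Bigr)^2dr^2+r^2dy^2 .
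\]
The data are unique up to order and a common change of sign of $\nu$ and the $w_j$ (Lemma \ref{unique}). So for a real metric, $\nu^2$ is real and the collection $\{\nu w_j\}$ is invariant under conjugation. Conversely, all such data give a real metric on an interval of values of $r$. In case (ii) the terms must be real or occur in conjugate pairs. The examples of \cite{V3} are of type (i) with $\nu=1$ and real $b_j$. Those of \cite{V1,V2} are of type (ii).
\end{rem}

\begin{rem}[Lorentzian signature]
The same equations classify the metrics $r^2(dy^2-dx^2)$; compare \cite[Problem 2]{MS}. In either signature the integrals are entire in $y$, by the argument of \S\ref{scheme}. Hence the canonical substitution $(y,p_y)\mapsto(iy,-ip_y)$ identifies the two algebras of integrals.
\end{rem}

\subsection{Second main result: Kruglikov's conjecture in all degrees}
The next theorem assumes neither a Killing field nor analyticity.

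\begin{thm}\label{gap}
Let $g$ be a smooth Riemannian metric of non-constant curvature on a connected surface. Then for every $d\ge0$,
\begin{equation}\label{bound}
\dim\F_d\le\bigl(\lfloor d/2\rfloor+1\bigr)^2 .
\end{equation}
If equality holds for $d=3$, then $g$ has a linear integral $L$ and a cubic integral functionally independent of $H$ and $L$. If equality holds for $d=2$ or for some $d\ge4$, then $g$ is Darboux-superintegrable.
\end{thm}

By \eqref{hilb}, the metrics of Theorem \ref{local} with $n=2$ attain \eqref{bound} for every $d$, and those with $n=3$ attain it for $d=3$. So among metrics of non-constant curvature, the ones classified in \cite{MS} are locally characterised by the single condition $\dim\F_3=4$. For constant curvature the local dimension is $(d+1)(d+2)/2$.

\subsection{Additional result: all solutions on the 2-sphere}

\begin{thm}\label{sphere}
A smooth metric on $S^2$ has a linear integral $L$ and a further integral, functionally independent together with $H$, if and only if up to isometry and scaling it has the form
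\begin{equation}\label{funk}
g=\bigl(1+h(\cos\vartheta)\bigr)^2d\vartheta^2+\sin^2\vartheta\,dy^2,\qquad \vartheta\in[0,\pi],\quad y\in\R/2\pi\mathbb Z,
\end{equation}
where
\begin{equation}\label{hsum}
h(s)=\sum_{j=1}^l\frac{q_j\,s}{\sqrt{1-b_j(1-s^2)}} .
\end{equation}
Here $l\ge0$, the $q_j$ are non-zero rational numbers with sum $0$, the $b_j\in\C\setminus[1,\infty)$ are distinct, the roots are principal, and $h$ maps $[-1,1]$ into $(-1,1)$.

The least degree of an additional integral is $n=\nu(1+\sum|q_j|)$, where $\nu$ is the least common denominator of the $q_j$. Every $n\ge3$ occurs. The constant multiples of these metrics are $C^\infty$-dense among the Zoll metrics of revolution on $S^2$.
\end{thm}

\section{Derivation of the principal equations}

\subsection{Standard facts and scheme of the proof}\label{scheme}
We use three facts throughout.

\smallskip\noindent(F1) \emph{An integral of degree $d$ on a connected surface is determined by its $d$-jet at one point, and $\dim\F_d\le(d+1)(d+2)/2$} \cite{Th,KM}. Hence a non-zero integral is non-zero on the fibres over an open dense set. In particular $\F$ is a domain, and restriction to an open subset is injective.

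\smallskip\noindent(F2) \emph{If the differential of the curvature vanishes nowhere, then $\dim\F_1\le1$. If also $\dim\F_2\ge4$, then some open subset carries a non-zero Killing field.} This is due to Darboux and Koenigs \cite{Koe}; see also \cite{Kr}.

\smallskip\noindent(F3) \emph{An integral $F$ on a punctured disc extends smoothly over the puncture.} Indeed, let $\varphi^t$ be the geodesic flow on unit covectors. For small $t>0$, the function $F\circ\varphi^t$ is smooth near the circle over the puncture. It equals $F$ on the dense set of covectors whose geodesics miss the puncture. The coefficients of $F$ depend linearly on its values on unit circles, so they extend smoothly.

\smallskip
Now let $g$ be given by \eqref{metric}, and put $u=r^2$ and $\kappa=r_x/r$. Let $D$ be $u/2$ times the derivative along the flow of $H$. Then
\[
Dx=p_x,\qquad Dy=L,\qquad Dp_x=\tfrac12u_xH=\kappa(p_x^2+p_y^2).
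\]
Since $p_x^2=uH-L^2$, a polynomial in the momenta that does not depend on $y$ is uniquely of the form $G_0+p_xG_1$. Here $G_0,G_1$ are polynomials in $H,L$ with coefficients depending on $x$. On such polynomials, $\partial_x$ will act on the coefficients. With $TG:=\frac12u_xHG+(uH-L^2)\partial_xG$, we have
\begin{equation}\label{T}
D(G_0+p_xG_1)=p_x\partial_xG_0+TG_1,\qquad
\partial_x\bigl((uH-L^2)G^2\bigr)=2G\,TG .
\end{equation}

\begin{lem}\label{invariant}
If $r$ is non-constant, every integral independent of $y$ lies in $\C[H,L]$.
\end{lem}

\begin{proof}
If $G_0+p_xG_1$ is an integral, then $\partial_xG_0=0$ and $TG_1=0$. So $(uH-L^2)G_1^2$ has constant coefficients. It is divisible by $cH-L^2$ for infinitely many $c$, and hence it is zero.
\end{proof}

An integral outside $\C[H,L]$ therefore depends on $y$, and so it is functionally independent of $H$ and $L$. Following \cite{MS}, we consider the action of $\partial_y$ on the finite-dimensional space $\F_d$. It shows that integrals are sums of terms $y^ke^{\mu y}$ with coefficients independent of $y$, so we may take $I'=\R$. If $\F\ne\C[H,L]$, at least one of two cases occurs:
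\begin{itemize}
\item[] \emph{Case 1.} Some integral $F\neq0$ satisfies $\partial_yF=i\nu F$ with $\nu\in\C\setminus\{0\}$.
\item[] \emph{Case 2.} Some integral $F$ satisfies $0\neq\partial_yF\in\C[H,L]$.
\end{itemize}
We derive \eqref{eqi} and \eqref{eqii} on subintervals in these two cases, and then extend them to $I$. Section \ref{algebra} determines the algebra.

\subsection{Case 1: a non-zero eigenvalue}
The isometry $y\mapsto-y$ acts on integrals, and we write this action as $F\mapsto F^\sigma$. The product $FF^\sigma$ was used in \cite{V3,DMPS}. Our further step is to split it into linear factors.

For $w^2=1-bu$, put $\Phi_w=r^{-1}(p_x+iwp_y)$. Where $w\ne0$ we have $w_x=\kappa(w-1/w)$, and therefore
\begin{equation}\label{Phi}
\Phi_w\Phi_{-w}=H-bL^2,\qquad
D\Phi_w=\frac\kappa r\Bigl(p_y^2-\frac iw\,p_xp_y\Bigr)=-\frac{i\kappa}{w}\,L\,\Phi_w .
\end{equation}

\begin{lem}\label{factor}
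In Case 1 there is a finite set $\Sigma$ with the following property. Over every interval on which $u\notin\Sigma$,
\[
F=c(H,L)\,e^{i\nu y}\prod_j\Phi_{w_j}\qquad\text{and}\qquad\kappa\sum_j\frac1{w_j}=\nu,
\]
where $c\in\C[H,L]$, the $w_j$ are nowhere vanishing smooth roots of $1-b_ju$ for constants $b_j$, and no two of them are opposite.
\end{lem}

\begin{proof}
The integral $FF^\sigma$ is non-zero, independent of $y$, and $\sigma$-invariant. By Lemma \ref{invariant}, it is a constant multiple of $L^{2k}\prod_j(H-b_jL^2)$ for some $k$ and $b_j$. Let $\Sigma$ consist of the numbers $1/b_j$ with $b_j\neq0$.

Where $u\notin\Sigma$, each $H-b_jL^2$ is a product of two distinct linear factors $\Phi_{\pm w_j}$, which $\sigma$ interchanges. Unique factorisation in each fibre gives
\[
F=c_0(x)e^{i\nu y}L^k\prod_j\Phi_{w_j}
\]
for some choice of the signs of the $w_j$. By continuity, the choice can be taken constant along the interval. The formula for $FF^\sigma$ shows that $c_0^2$ is constant, and hence so is $c_0$. Absorb each pair of opposite factors into $c(H,L)$. By \eqref{Phi}, $DF=iL(\nu-\kappa\sum1/w_j)F$, which gives the equation.
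\end{proof}

Dividing $\nu$ and the multiplicities by the greatest common divisor of the latter, we obtain (i) on the interval. Conversely, if (i) holds, then \eqref{Phi} shows that $F_\pm$ are integrals and satisfy the stated relation.

\subsection{Case 2: a Jordan block}\label{case2}
Let $\partial_yF=N\in\C[H,L]$ with $N\neq0$. For the moment $N$ is any such polynomial. Write $F=yN+G_0+p_xG$. By \eqref{T}, the condition $DF=0$ means that $\partial_xG_0=0$ and
\begin{equation}\label{GN}
LN+TG=0 .
\end{equation}
Put $a=L^2/H$, and use $u$ as a coordinate on an interval where $u_x\ne0$. By homogeneity, $G=N\,(L/H)\,\beta(u,a)$, where $\beta$ is rational in $a$. Its poles lie in a finite set $\Sigma$ depending only on $N$. Equation \eqref{GN} becomes
\begin{equation}\label{beta}
2x_u+\beta+2(u-a)\beta_u=0 .
\end{equation}
Expand $\beta$ in partial fractions, with top coefficients that are not identically zero:
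\[
\beta=\sum_{k=0}^{m_0-1}e_k(u)a^k+\sum_{j=1}^l\sum_{k=1}^{m_j}\frac{c_{jk}(u)}{(a-a_j)^k}.
\]
Set $c_{j,m_j+1}=0$, $e_{m_0}=0$ and $e_{-1}=\sum_jc_{j1}-x$. Then \eqref{beta} is equivalent to
\begin{equation}\label{rec}
\begin{aligned}
2c_{j,k+1}'&=c_{jk}+2(u-a_j)c_{jk}'&&(1\le k\le m_j),\\
2e_{k-1}'&=e_k+2ue_k'&&(0\le k\le m_0).
\end{aligned}
\end{equation}

Suppose that $u\notin\Sigma$ on the interval, and write $t=u-a_j$. We use $(1+2t\partial_t)t^s=(1+2s)t^s$ and descending induction on $k$. This shows that $c_{jk}$ is a linear combination of
\[
t^{-1/2},\ t^{-3/2},\ \dots,\ t^{k-m_j-1/2}
\]
with non-zero last coefficient. Likewise, $e_k$ is a polynomial of degree $m_0-1-k$. Hence $x=\sum_jc_{j1}-e_{-1}$ has the form \eqref{eqii}.

Conversely, suppose that (ii) holds. Then $x$ is an analytic function of $u$, so $u_x\ne0$ everywhere. Let $c_{j1}$ be the $j$th term of the sum in \eqref{eqii}, let $e_{-1}=-P_0$, and solve \eqref{rec} upwards. For $c_{j,k+1}$ take the solution that contains only half-integer powers of $t$, and for $e_k$ take the unique polynomial solution. The recursions end with
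\[
c_{j,m_j}=\mathrm{const}\cdot t^{-1/2}\neq0
\qquad\text{and, if $m_0\ge1$,}\qquad e_{m_0-1}=\mathrm{const}\neq0 .
\]
Now let $N$ be as in Theorem \ref{local}. It is the least common denominator of $(L/H)\beta$. So
\[
G:=N\,(L/H)\,\beta
\]
is a polynomial in $H,L$, it is coprime to $N$ for every $x$, and it satisfies \eqref{GN}. Thus $F_1=yN+p_xG$ is an integral.

Put $S(x)=(uH-L^2)G^2$. By \eqref{T} and \eqref{GN}, $\partial_xS=-2LNG$. Therefore
\begin{equation}\label{rel}
F_1^2=y^2N^2+2yNp_xG+S(x)=NF_2+S(x_0).
\end{equation}
Since $S(x_0)\in\C[H,L]$, it follows that $F_2$ is an integral too.

\subsection{Extension to the whole interval}

\begin{lem}\label{extend}
Let $u$ be non-constant and let $\Sigma$ be finite. Suppose that on each component of $\{x\in I: u_x\ne0,\ u\notin\Sigma\}$ one of the principal equations holds. Then $u$ is real-analytic on $I$ and satisfies one principal equation on all of $I$.
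\end{lem}

\begin{proof}
On a component $J$, the coordinate $x$ is an analytic function of $u$. Let $x_1\in I$ be an endpoint of $J$, and let $u_1=u(x_1)$. In case (ii), $u_1$ differs from all $a_j$, because $x$ stays bounded. In case (i),
\begin{equation}\label{xu}
x_u=\frac1{2\nu u}\sum_j\frac1{w_j},
\end{equation}
and the terms that blow up at $u_1$, if there are any, are equal and cannot cancel. This leaves two possibilities.
\begin{itemize}
\item $x$ is analytic in $u$ at $u_1$. Its derivative there is non-zero, since $u_x$ is bounded.
\item $x$ is analytic in $|u-u_1|^{1/2}$, with non-zero derivative at $0$.
\end{itemize}
In both, $u|_J$ extends analytically past $x_1$. In the first, $u_x(x_1)\neq0$. In the second, $u_x(x_1)=0\neq u_{xx}(x_1)$. So $x_1$ is also an endpoint of a component on its other side, and the same argument applies to that component. The two analytic extensions have the same Taylor series at $x_1$, because $u$ is smooth. Hence $u$ is analytic near $x_1$. In case (i), each $1-b_ju$ is non-zero at $x_1$ or has a double zero there, so the $w_j$ extend analytically. In either case the equation continues past $x_1$.

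Now take a maximal interval on which $u$ is analytic and satisfies one fixed principal equation. Suppose that it has an endpoint $x_1\in I$. The critical values of $u$ on this interval belong to the finite set of the $1/b_j$, and consecutive critical points have different values. By continuity of $u$, critical points cannot accumulate at $x_1$. So $x_1$ is an endpoint of a component, and the equation continues past it. This contradicts maximality.
\end{proof}

This proves the equivalence in Theorem \ref{local} and the analyticity of $r$.

\section{Uniqueness of the principal equation and the algebra of integrals}\label{algebra}

Fix an interval on which $u_x\ne0$ and no $w_j$ vanishes. In an equation $\kappa\sum1/w_j=\nu$, let $k_b$ be the number of $w_j$ equal to a chosen branch of $\sqrt{1-bu}$, minus the number equal to the opposite branch.

\begin{lem}\label{unique}
No function $r$ satisfies both {\rm(i)} and {\rm(ii)}. In {\rm(i)} the numbers $k_b/\nu$ are determined by $r$, and in {\rm(ii)} all the terms are.
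\end{lem}

\begin{proof}
The functions $1$ and $\sqrt{u-a}$, $a\in\C$, are linearly independent over $\C(u)$. Decompose $x_u$ accordingly. By \eqref{xu}, its components in case (i) are constant multiples of $u^{-1}$ and of $u^{-1}(u-a)^{-1/2}$ with $a\neq0$. In case (ii) they are a polynomial and terms that grow like $|u-a_j|^{-m_j-1/2}$ at $a_j$, where $m_j\ge1$. The two lists have no non-zero member in common, and $x_u\ne0$. Uniqueness follows by comparing components.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{local}]
Suppose that (i) holds. Then Case 2 does not occur, and we claim that $\partial_y$ is diagonalisable on each $\F_d$. Otherwise there are integrals $F$ and $F_0\neq0$ with $(\partial_y-\mu)F=F_0$ and $\partial_yF_0=\mu F_0$. Then $\partial_y(FF_0^\sigma)=F_0F_0^\sigma$ is a non-zero element of $\C[H,L]$, which is Case 2.

Let $F$ be an eigenvector with eigenvalue $i\nu'\ne0$. Lemma \ref{factor} factors $F$ over a subinterval, with signed multiplicities $k_b'$. By Lemma \ref{unique}, $k_b'=(\nu'/\nu)k_b$. The $k_b$ have greatest common divisor $1$, so $\nu'/\nu=\pm m$ for a positive integer $m$. Thus $F=c(H,L)F_\pm^m$ over the subinterval, and everywhere by (F1). Hence $\F$ is a free $\C[H,L]$-module with basis
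\[
1,\ F_+,\ F_-,\ F_+^2,\ F_-^2,\ \dots
\]

Suppose that (ii) holds. Then Case 1 does not occur, so all integrals are polynomial in $y$. Let $\mathcal R$ be the algebra generated by $H,L,F_1,F_2$. By \eqref{rel}, it is spanned over $\C[H,L]$ by
\[
1,\ F_1,\ F_2,\ F_1F_2,\ F_2^2,\ F_1F_2^2,\ \dots
\]
These have distinct degrees in $y$, so they form a basis.

If an integral $F$ has degree $k$ in $y$, its leading coefficient $c$ lies in $\C[H,L]$ by Lemma \ref{invariant}. The integral $N^kF-cF_1^k$ has smaller degree in $y$. By induction, $N^mF\in\mathcal R$ for some $m$. To prove $\F=\mathcal R$, it therefore suffices to show the following: if $\pi$ is an irreducible factor of $N$, $F\in\F$ and $\pi F\in\mathcal R$, then $F\in\mathcal R$.

Write $\pi F=\sum_k(A_k+B_kF_1)F_2^k$ with $A_k,B_k\in\C[H,L]$. Suppose that $A_k$ and $B_k$ are not both divisible by $\pi$ for some $k$, and take the largest such $k$. Fix $x$. Modulo $\pi$ we have $F_1\equiv p_xG$ and $F_2\equiv2yp_xG+(\text{a term free of }y)$. The coefficient of $y^k$ gives
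\[
(A_k+B_kp_xG)(p_xG)^k\equiv0 .
\]
Multiply by $(p_xG)^k$ and separate the parts even and odd in $p_x$. Then $\pi$ divides $A_kS(x)^k$ and $B_kGS(x)^k$. But $G$ and $S(x)=(uH-L^2)G^2$ are coprime to $N$, a contradiction. So $F\in\mathcal R$.

In both cases the basis has degrees $0,n,n,2n,2n,\dots$. This gives \eqref{hilb} and shows that there is no further relation.
\end{proof}

\section{Number of independent integrals. Proof of the gap conjecture}

\subsection{Leading coefficients}
Let $U$ be a disc with an isothermal coordinate $z$. Then $H=\rho\,p\bar p$ with $\rho>0$, where $p,\bar p$ are the momenta conjugate to $z,\bar z$. We treat $p$ and $\bar p$ as independent complex variables.

For $F\in\F_d(U)$, let $\tau F$ and $\bar\tau F$ be the coefficients of $p^d$ and $\bar p^d$. The coefficient of $p^{d+1}$ in $\{H,F\}=0$ shows that $\tau F$ is holomorphic, a classical observation \cite{Kol}. Also $\bar\tau F$ is the conjugate of $\tau\bar F$. The map $\tau$ is multiplicative, and for $F,G\in\F_d$,
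\begin{equation}\label{bracket}
\tau\{F,G\}=\pm d\,\bigl(\tau F\,(\tau G)'-(\tau F)'\,\tau G\bigr).
\end{equation}
The common kernel of $\tau$ and $\bar\tau$ on $\F_d$ is $H\F_{d-2}$. Put
\[
W_d=\tau(\F_d),\qquad \delta_d=\dim\F_d-\dim\F_{d-2}=\dim\,(\tau,\bar\tau)(\F_d)\le2\dim W_d .
\]

A large space $W_d$ forces the algebra of integrals to grow fast. We first bound this growth under the assumption
\begin{equation}\label{hyp}
\dim\F_2(U')\le3\quad\text{for every connected open }U'\subset U .
\end{equation}

\subsection{Growth of the algebra of integrals}

\begin{prop}\label{growth}
Assume \eqref{hyp}. Let $F,G\in\F_d(U)$ be real, with $\tau F,\tau G$ linearly independent, and put $C=\{F,G\}$. Let $B\subset\F(U)$ be a finitely generated graded subalgebra that contains $H,F,G,C$. Then there is $e_0\ge1$ such that
\[
\dim B_e\le\tfrac16e^2+O(e)\qquad\text{for $e$ divisible by $e_0$}.
\]
\end{prop}

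The proof represents the points of $U$ by rational curves on a complex surface, as in the twistor constructions of Hitchin \cite{Hi} and LeBrun and Mason \cite{LM}. Here the surface is built from the integrals, and it is projective. That (F1) forces algebraic relations between integrals was observed by Matveev \cite{Ma}. For the facts on surfaces that we use, see \cite{BHPV}.

\begin{proof}
By (F1) we may shrink $U$, and we do so finitely many times.

\smallskip\emph{Step 1: the surface.} The algebra $B$ is a domain. Let $K$ be the function field of $X_0=\operatorname{Proj}B$. It consists of the quotients of elements of $B$ of equal degree, and it contains
\[
\zeta=F/G,\qquad h_1=H^d/F^2,\qquad h_2=H^d/G^2,\qquad f=HC^2/G^4 .
\]
On $\{\bar p=0\}$ the function $h_2$ vanishes, while $\zeta$ restricts to the non-constant function $\zeta_0(z)=\tau F/\tau G$. So $\zeta$ and $h_2$ are algebraically independent. Since $h_2/h_1=\zeta^2$, so are $h_1$ and $h_2$. On the other hand, $\dim B_e=O(e^2)$ by (F1). Hence $X_0$ is a surface.

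Choose $e_0$ such that $B_{e_0}$ generates $\bigoplus_mB_{me_0}$, and use $B_{e_0}$ to embed $X_0$ in a projective space. Choose a smooth projective surface $X$, with a birational morphism to $X_0$, on which $\zeta,h_1,h_2,f$ are morphisms to $\PP^1$. Let $E$ be the pull-back to $X$ of the hyperplane class. Then
\begin{equation}\label{HP}
\dim B_{me_0}=\tfrac12E^2m^2+O(m).
\end{equation}

\smallskip\emph{Step 2: the rational curves.} Embed $X$ in a projective space. Its homogeneous coordinates are proportional to elements of $B$ of a common degree. On the fibre over $z\in U$ these elements are binary forms in $p,\bar p$. The degree of their greatest common divisor is upper semicontinuous in $z$. After shrinking $U$ this degree is constant, and the normalised common divisor depends smoothly on $z$. Cancelling it gives a smooth map
\[
\phi:U\times\PP^1\to X,\qquad\text{holomorphic in }t=[p:\bar p].
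\]
Write $\phi_z=\phi(z,\cdot)$. Being given by integrals, $\phi$ is constant along the geodesic flow on real covectors. The degree of $\phi_z^*Y$ is independent of $z$ for every divisor class $Y$. By (F1), given finitely many elements of $K$, we may shrink $U$ so that their pull-backs by $\phi_z$ are their restrictions to the fibre over $z$. We do this for $\zeta,h_1,h_2,f$ and for the coordinates of $X_0$. In particular,
\begin{equation}\label{degE}
0\le\deg\phi_z^*E\le e_0 .
\end{equation}

Let $t_+=[1:0]$ and $t_-=[0:1]$. By \eqref{bracket}, $\tau C\not\equiv0$. Shrink $U$ so that $\tau F,\tau G,\tau C,\zeta_0'$ and $\operatorname{Im}\zeta_0$ vanish nowhere. Since $F,G,C$ are real, we obtain:
\begin{itemize}
\item $h_1\circ\phi_z$ and $h_2\circ\phi_z$ vanish exactly at $t_+$ and $t_-$;
\item $f\circ\phi_z$ has simple zeros at $t_+$ and $t_-$;
\item $\zeta(\phi_z(t_+))=\zeta_0(z)$ and $\zeta(\phi_z(t_-))=\overline{\zeta_0(z)}$.
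\end{itemize}
Consider the reduced curve in $X$ formed by the zeros of $h_1,h_2,f$. By the last item, we may assume that the points $\phi_z(t_\pm)$ avoid its finitely many singular points. They then lie on components $\Delta_\pm$ that do not depend on $z$, and $h_1,h_2,f$ all vanish on these components. Let $\Delta=\Delta_+\cup\Delta_-$, taken reduced; the two components may coincide. The first two items give
\begin{equation}\label{null}
\phi_z^*\Delta=t_++t_- .
\end{equation}
Every other zero curve of $h_1$ or $h_2$ is disjoint from $\phi_z(\PP^1)$.

Fix $z_0\in U$, and put $\gamma=\phi_{z_0}$ and $\Gamma=\gamma(\PP^1)$. By the three items, $t_+$ is the only preimage of $\gamma(t_+)$, and $\gamma$ is unramified there. So $\gamma$ is birational onto $\Gamma$, and $\Delta\cdot\Gamma=2$.

\smallskip\emph{Step 3: the self-intersection of $\Gamma$.} Let $0\neq\xi\in T_{z_0}U$. Then $\partial_t\phi\wedge\partial_\xi\phi$ defines a holomorphic section of $\gamma^*K_X^{-1}\otimes K_{\PP^1}$, where $K_X$ and $K_{\PP^1}$ are the canonical bundles. This section is non-zero at $t_+$. Indeed, $f(\phi_z(t_+))=0$ for all $z$, so at $t_+$
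\[
(df\wedge d\zeta)(\partial_t\phi,\partial_\xi\phi)=\partial_t(f\circ\gamma)\cdot\zeta_0'(z_0)\,dz(\xi)\neq0 .
\]
The section vanishes at the point $t$ given by the covector dual to $\xi$. There $\partial_\xi\phi$ is a multiple of $\partial_t\phi$, because $\phi$ is constant along the geodesic flow. Hence $-K_X\cdot\Gamma-2\ge1$, and the adjunction formula gives
\begin{equation}\label{adj}
\Gamma^2=-K_X\cdot\Gamma-2+2p_a(\Gamma)\ge1+2p_a(\Gamma).
\end{equation}

If $\Gamma^2\ge3$, the Hodge index theorem and \eqref{degE} give
\[
E^2\le(E\cdot\Gamma)^2/\Gamma^2\le e_0^2/3 ,
\]
and the proposition follows from \eqref{HP}.

\smallskip\emph{Step 4: $\Gamma^2\le2$ is impossible.} Suppose that $s=\Gamma^2\le2$. By \eqref{adj}, $\Gamma$ is a smooth rational curve and $s\in\{1,2\}$. Then $X$ is rational \cite[Proposition V.4.3]{BHPV}, so $H^1(X,\mathcal O_X)=0$. The exact sequence
\[
0\to\mathcal O_X\to\mathcal O_X(\Gamma)\to\mathcal O_{\PP^1}(s)\to0
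\]
shows that $|\Gamma|$ defines a morphism $\pi:X\to\PP^{s+1}$. Its image $Q$ is a non-degenerate surface, and $\deg\pi\cdot\deg Q=s$. So $\pi$ is birational, and $Q$ is the plane or an irreducible quadric.

The curves contracted by $\pi$ are those with zero intersection number with $\Gamma$. They are disjoint from every $\phi_z(\PP^1)$, and outside them $\pi$ is an isomorphism onto its image. The curve $\pi(\Delta)$ is reduced of degree $2$. Thus either it is cut out on $Q$ by a form $q$ of degree $2/s$, or it consists of two skew lines on a smooth quadric.

In the second case, $1/h_1$ and $1/h_2$ have poles on $Q$ only along the two lines. They are therefore constant on the other lines of the same ruling. This contradicts their algebraic independence.

In the first case, the divisor of $q$ pulls back under $\pi\circ\phi_z$ to $t_++t_-$, by \eqref{null}. Let $q'$ be any form of the same degree as $q$. Then
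\[
H\cdot(q'/q)\circ\pi\circ\phi
\]
is homogeneous of degree $2$ and has no poles on any fibre, so it is polynomial in the momenta. It is smooth in $z$ and constant along the flow, so it is a quadratic integral. It is non-zero if $q'\ne0$, by (F1). We obtain six independent quadratic integrals if $s=1$, and four if $s=2$. Both contradict \eqref{hyp}.
\end{proof}

\subsection{Bounds on the leading coefficients}
We use an elementary fact. If $V,V'$ are non-zero finite-dimensional spaces of meromorphic functions on $U$, their products span a space of dimension at least $\dim V+\dim V'-1$. To see this, count the orders of vanishing that occur at one point.

Call $U$ \emph{split} if some integral $P$ on $U$ has $\tau P\ne0$ and $\bar\tau P=0$. If $U$ is not split, conjugation shows that $\tau$ and $\bar\tau$ have the same kernel, so that $\delta_d=\dim W_d$.

\begin{lem}\label{W}
Assume \eqref{hyp}. Then $\dim W_d\le 2d/3+1$. If $U$ is split, then $\dim W_d\le d/3+1$.
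\end{lem}

\begin{proof}
We may assume that $k=\dim W_d-1\ge1$. Choose real $F,G\in\F_d$ with $\tau F,\tau G$ independent, and put $C=\{F,G\}$. Let $B$ be generated by $H$, $\F_d$ and $C$, together with $P$ and $\bar P$ in the split case. This algebra is invariant under conjugation.

Every large integer $e$ can be written as $md+j(2d-1)$ with $0\le j<d$ and $m\ge0$. The space $\tau(B_e)$ contains $(\tau C)^j$ times all products of $m$ elements of $W_d$. Hence
\[
\dim\tau(B_e)\ge mk+1\ge ke/d-O(1).
\]
Since $HB_{e-2}$ is annihilated by $\tau$ and $\bar\tau$, we have
\[
\dim B_e\ge\dim B_{e-2}+\dim\,(\tau,\bar\tau)(B_e).
\]
Summing gives $\dim B_e\ge ke^2/(4d)-O(e)$. By Proposition \ref{growth}, $k\le2d/3$.

In the split case put $e'=e-\deg P$. The images of $PB_{e'}$ and $\bar PB_{e'}$ under $(\tau,\bar\tau)$ lie in complementary summands, and each has dimension $\dim\tau(B_{e'})$. So the lower bound doubles, and $k\le d/3$.
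\end{proof}

\begin{lem}\label{delta}
Assume \eqref{hyp}. Then $\delta_d\le2\lfloor d/3\rfloor+2$ for all $d$, and $\delta_3\le3$.
\end{lem}

\begin{proof}
By Lemma \ref{W}, $\delta_d\le\lfloor2d/3\rfloor+1$ if $U$ is not split, and $\delta_d\le2\lfloor d/3\rfloor+2$ if it is. It remains to exclude $\delta_3=4$ in the split case.

If $\delta_3=4$, then $\dim W_3=2$ and $(\tau,\bar\tau)(\F_3)=W_3\oplus\overline{W_3}$. So there are cubic integrals $P_1,P_2$, both divisible by $p$, with $\tau P_1,\tau P_2$ independent. A non-zero combination $R$ of $\bar P_1$ and $\bar P_2$ has the form
\[
R=\bar p^{\,m}(c\,p^{3-m}+\cdots),\qquad 1\le m\le3,\quad c\not\equiv0 .
\]
The functions $RP_1^jP_2^{m-j}/H^m$, for $0\le j\le m$, are polynomial integrals of degree $3+m$. Their leading coefficients $c\rho^{-m}(\tau P_1)^j(\tau P_2)^{m-j}$ are independent. Lemma \ref{W} gives $m\le(3+m)/3$, so $m=1$.

This holds for every $R$. Hence the coefficients $c_1,c_2$ of $p^2\bar p$ in $\bar P_1,\bar P_2$ are linearly independent. The four products $(c_i/\rho)\,\tau P_j$ lie in $W_4$, and in particular the $c_i/\rho$ are meromorphic. So $\dim W_4\ge3$, whereas Lemma \ref{W} gives $\dim W_4\le7/3$.
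\end{proof}

\subsection{Proof of Theorem \ref{gap}}
Choose an isothermal disc $U\subset M$ on which the differential of the curvature vanishes nowhere. By (F1), it suffices to prove \eqref{bound} on one open subset of $U$.

Suppose that \eqref{hyp} fails. By (F2), some rectangle $U'\subset U$ carries a metric \eqref{metric} with $\dim\F_2\ge4$ and $\dim\F_1=1$. Theorem \ref{local} applies with $n=2$, and \eqref{hilb} gives
\[
\dim\F_d(U')=(\lfloor d/2\rfloor+1)^2\qquad\text{for all }d.
\]

Suppose that \eqref{hyp} holds, and put $U'=U$. We have $\delta_0=1$, and $\delta_1\le1$ by (F2). Together with Lemma \ref{delta}, this gives
\[
\delta_d\le2\lfloor d/2\rfloor+1,\qquad\text{strictly if $d=2$ or $d\ge4$.}
\]
Summing over $d,d-2,\dots$ proves \eqref{bound}, with strict inequality if $d=2$ or $d\ge4$. For $d=3$, equality requires $\delta_1=1$.

Now let equality hold on $M$ for some $d\ge2$. Then every element of $\F_d(U')$ extends to $M$. So does every element $F$ of $\F_{d-2}(U')$. Indeed, the leading coefficients of the extension of $HF$ vanish on $U'$. They vanish everywhere by analytic continuation, so the extension is divisible by $H$. We iterate this observation.

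If $d$ is even, then \eqref{hyp} fails, and $\dim\F_2(M)=\dim\F_2(U')=4$.

If $d$ is odd, then $\dim\F_3(M)=4$, and $U'$ has a linear integral $L\neq0$, which extends to $M$. By Lemma \ref{invariant}, any cubic integral outside the span of $L^3$ and $LH$ is functionally independent of $H$ and $L$. This settles $d=3$.

Finally, let $d\ge5$ be odd. Then \eqref{hyp} fails, so $\dim\F_2(U')=4$. For $Q\in\F_2(U')$, the product $LQ$ extends to some $F\in\F_3(M)$. In any rectangle \eqref{metric}, the coefficient $a$ of $p_x^3$ in $F$ is analytic in $y$ and satisfies $(r^3a)_x=0$. So if $a$ vanishes on an open subset of the rectangle, it vanishes on all of it. The zeros of a Killing field are isolated, and hence $L$ divides $F$ on their connected complement. By (F3), $F/L$ extends to $M$. Thus $\dim\F_2(M)=4$. \qed

\section{Global solutions}

We use the following result \cite[Corollary 4.16]{Be}. Up to isometry and scaling, the Zoll metrics of revolution on $S^2$ are exactly the metrics \eqref{funk} in which $h:[-1,1]\to(-1,1)$ is smooth and odd with $h(1)=0$.

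\begin{proof}[Proof of Theorem \ref{sphere}]
\emph{Necessity.} A non-zero Killing field on $S^2$ generates a circle action with two fixed points. Outside them $g$ has the form \eqref{metric}, with $x\in\R$ and $y\in\R/2\pi\mathbb Z$. The function $r$ has a critical point, so Theorem \ref{local} gives case (i). By the proof of Lemma \ref{extend}, the critical points of $r$ are exactly the zeros of the $w_j$, and these zeros are simple.

Let $x_0$ be the first critical point, and scale $g$ so that $r(x_0)=1$. The functions $w_j$ that vanish at $x_0$ have $b_j=1$. The others have $b_j\notin[1,\infty)$, because they do not vanish for $x\le x_0$. Beyond $x_0$ the function $r$ decreases. It has no further critical point, since no $w_j$ vanishes while $0<r<1$. So there is an analytic coordinate $\vartheta\in(0,\pi)$ with $r=\sin\vartheta$, and the $w_j$ with $b_j=1$ equal $\pm\cos\vartheta$. Collecting equal terms in \eqref{eqi} gives
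\[
r\,dx=\frac1\nu\Bigl(k_0+\sum_{j=1}^l\frac{k_j\cos\vartheta}{\sqrt{1-b_j\sin^2\vartheta}}\Bigr)d\vartheta,
\]
where $k_0,\dots,k_l$ are non-zero integers with greatest common divisor $1$. We may take $k_0>0$.

Smoothness of $g$ at the poles requires the coefficient of $d\vartheta$ to equal $1$ at $\vartheta=0$ and at $\vartheta=\pi$. Thus
\[
k_0+\sum_{j\ge1}k_j=\nu=k_0-\sum_{j\ge1}k_j ,
\]
so $\nu=k_0$ and $\sum_{j\ge1}k_j=0$. This is \eqref{funk}--\eqref{hsum} with $q_j=k_j/\nu$. Since $h$ is odd and $1+h>0$, we have $|h|<1$.

\emph{Sufficiency.} Let $h$ be as in the theorem. Then \eqref{funk} is a smooth Zoll metric by the result quoted above. Outside the poles it satisfies (i), with $w=\cos\vartheta$ taken $\nu$ times and $w=\operatorname{sgn}(q_j)\sqrt{1-b_j\sin^2\vartheta}$ taken $\nu|q_j|$ times. Since $\nu$ is an integer, $F_\pm$ are $2\pi$-periodic in $y$. They extend over the poles by (F3). The formula for $n$ now follows from Theorem \ref{local}. To realise a given $n\ge3$, take $q_1=-q_2=1/(n-2)$ and two distinct small real numbers $b_1,b_2$.

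\emph{Density.} Put $\psi_b(s)=s\,(1-b(1-s^2))^{-1/2}$. Consider the closure in $C^\infty[-1,1]$ of the rational span of the functions $\psi_b-\psi_0$, $-1<b<1$. It is a closed real subspace, so it contains the derivatives $\partial_b^k\psi_b|_{b=0}$ for $k\ge1$. These are non-zero multiples of $s(1-s^2)^k$, and they span the odd polynomials that vanish at $1$. Hence the closure contains every smooth odd $h$ with $h(1)=0$. The condition $|h|<1$ is open.

Finally, \eqref{funk} differs from the round metric by $(2h+h^2)(1-s^2)^{-1}ds^2$, where $s=\cos\vartheta$ is a smooth function on $S^2$. So convergence of $h$ in $C^\infty[-1,1]$ gives convergence of the metrics in $C^\infty(S^2)$.
\end{proof}

\section{Conclusion}

A surface metric with a Killing field and one more polynomial integral is given by one of two explicit formulas, and a single integer $n$ determines the number of its integrals in every degree. Among all metrics of non-constant curvature, those with $n=2$ have the most integrals in every degree. In degree three they share the maximum with the metrics with $n=3$. Two questions are not answered here.

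\begin{prob}
Classify the superintegrable metrics that have no Killing field.
\end{prob}

The surface $X$ and the curves $\phi_z$ in the proof of Proposition \ref{growth} do not depend on a symmetry, and may serve as a starting point.

\begin{prob}
Does Theorem \ref{gap} hold in Lorentzian signature?
\end{prob}

Our proof uses the fact that complex conjugation interchanges the two null directions, so it covers only the Riemannian case.

\end{document}
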